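\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}

\title{Hanner polytopes and symplectic balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the interior of the lagrangian product of a Hanner polytope and its polar is symplectomorphic to a ball, in every dimension. This answers a question from Ostrover's 2014 ICM address. The proof rests on a replacement principle: in a domain fibered by nested open sets, we show that the fibers can be replaced by symplectomorphic ones, whatever their dimension and however singular their boundaries. As further applications, we prove that the symplectic type of a $p$-product of star-shaped domains depends only on the symplectic types of the factors, and that the open disk cotangent bundle of a hemisphere of any dimension is a ball.
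\end{abstract}

\section{Introduction}

Several domains of geometric origin have turned out to be toric domains in other coordinates. Ramos \cite{Ram} discovered this for the lagrangian bidisk, and further examples were found in \cite{RS,ORS,FRV}. In \cite{FR}, Ferreira and Ramos showed that the open disk cotangent bundle of a two-dimensional hemisphere is a ball. Their method is to exhaust the domain by compact pieces carrying an integrable system, to pass to action-angle coordinates on each piece, and to take a limit.

A family of domains for which such a description has long been sought comes from convex geometry. Let $K\subset\R^n$ be a convex body which is symmetric, i.e., $K=-K$, and let $K^\circ=\{p\mid \langle q,p\rangle\le 1\text{ for all }q\in K\}$ be its polar. For $K_i\subset\R^{n_i}$, let $K_1\oplus K_2$ be the convex hull of $K_1\times\{0\}$ and $\{0\}\times K_2$. A \emph{Hanner polytope} is a body obtained from copies of $[-1,1]$ by the operations $\times$ and $\oplus$ and by linear isomorphisms. These polytopes are the equality cases in Mahler's conjecture, which is the following statement about $K$:
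\begin{equation}\label{eq:mahler}
\vol(K)\vol(K^\circ)\ge \frac{4^n}{n!},\quad\text{with equality only if $K$ is a Hanner polytope.}
\end{equation}
Artstein-Avidan, Karasev and Ostrover \cite{AKO} proved that $K\times K^\circ\subset\R^{2n}$ always has Hofer--Zehnder capacity $4$. So for a Hanner polytope this product has both the capacity and the volume of a ball. Ostrover asked in \cite[\S 5]{Ost} whether its interior is in fact symplectomorphic to a ball. The purpose of this article is to show that it is.

We use coordinates $z=(q,p)$ on $\C^n=\R^n\times\R^n$ and the form $\omega_0=\sum dq_i\wedge dp_i$, and we write $X\cong Y$ when $X$ and $Y$ are symplectomorphic. Ellipsoids and balls are open:
\[
E(a_1,\dots,a_n)=\Big\{z\in\C^n\ \Big|\ \sum_i\frac{\pi|z_i|^2}{a_i}<1\Big\},\qquad B^{2n}(a)=E(a,\dots,a).
\]
The lagrangian product of $K,T\subset\R^n$ is $K\times_L T=\{(q,p)\mid q\in K,\ p\in T\}$. For a symmetric convex body $K$ we put
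\[W(K)=\Int K\times_L\Int K^\circ.\]
A \emph{star-shaped domain} is a nonempty open subset $X$ of a Euclidean space such that $sX\subset X$ for $0\le s\le 1$. No regularity of its boundary is assumed. The symplectic $2$-product of star-shaped domains $X_i\subset\R^{2n_i}$ is
\[X_1\times_2X_2=\bigcup_{0<t<1}\sqrt t\,X_1\times\sqrt{1-t}\,X_2.\]

\begin{theorem}\label{thm:hanner}
For every Hanner polytope $K\subset\R^n$,
\[(W(K),\omega_0)\cong(B^{2n}(4),\omega_0).\]
Moreover, for arbitrary symmetric convex bodies $K_1$ and $K_2$,
\begin{enumerate}[label=(\roman*)]
\item $W(K_1\times K_2)\cong W(K_1)\times_2W(K_2)$,
\item $W(K_1\oplus K_2)\cong W(K_1)\times_2W(K_2)$.
\end{enumerate}
\end{theorem}

\begin{rmk}
The first assertion was known for cubes and cross-polytopes, see \cite{Sch,LMS,RS}. Up to linear maps, these are all the Hanner polytopes only when $n\le3$. The first new case is the prism over an octahedron. Evidence for the general case came from Balitskiy's study \cite{Bal} of closed billiard trajectories in Hanner polytopes. There are also results on the Gromov width of polar products, for instance \cite{Kar,Vic}. However, knowing that the Gromov width is $4$ does not answer the question, because a volume filling embedding need not be onto.
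\end{rmk}

We deduce Theorem \ref{thm:hanner} from two results. For comparison with the first, we recall one way of reading the computation in \cite[\S 5]{FR}. Fixing the value of the angular momentum leaves a region in the $(r,p_r)$-plane. Action-angle coordinates replace each of these nested regions by a round disk of the same area, at the cost of a shift in the angle conjugate to the angular momentum. We will make the same replacement for regions of any dimension.

A \emph{filtration} in a symplectic manifold $(M,\omega)$ is a family $U=(U_t)_{t>0}$ of open subsets such that $U_t=\bigcup_{s<t}U_s$ for all $t$. We set $U_0=\emptyset$ and $U_\infty=\bigcup_tU_t$. The \emph{track}
\[\widehat U=\{(t,x)\in(0,\infty)\times M\mid x\in U_t\}=\bigcup_{s>0}(s,\infty)\times U_s\]
is open. We say that $U$ is \emph{equivalent} to a filtration $V$ in $(M',\omega')$ if there are smooth maps $\varphi:\widehat U\to M'$ and $G:\widehat U\to\R$ such that each $\varphi_t=\varphi(t,\cdot)$ is a diffeomorphism from $U_t$ onto $V_t$ and
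\begin{equation}\label{eq:equiv}
\varphi^*\omega'=\omega+dt\wedge dG.
\end{equation}
Thus $\varphi_t$ is a family of symplectomorphisms generated by a Hamiltonian. Nothing is required near the boundary of $U_t$. Given a function $h:N\to[0,\infty]$, we define
\[U[h]=\{(x,y)\in M\times N\mid x\in U_{h(y)}\}.\]

\begin{theorem}\label{thm:fibered}
Let $U$ and $V$ be equivalent filtrations in $(M,\omega)$ and $(M',\omega')$. Let $(N,\sigma)$ be a symplectic manifold and let $h:N\to[0,\infty]$ be lower semicontinuous. Then $U[h]$ and $V[h]$ are open, and
\[(U[h],\omega\oplus\sigma)\cong(V[h],\omega'\oplus\sigma).\]
\end{theorem}

The second result applies this replacement to each factor of a product. Its hypotheses involve single symplectomorphisms instead of families, which is what makes an induction possible.

\begin{theorem}\label{thm:products}
Let $A$ be any subset of $(0,\infty)^m$ and let $X_i\subset\R^{2n_i}$, $i=1,\dots,m$, be star-shaped domains. Put
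\[X_A=\bigcup_{t\in A}\sqrt{t_1}\,X_1\times\dots\times\sqrt{t_m}\,X_m.\]
\begin{enumerate}[label=(\alph*)]
\item If $K_i\subset\R^{n_i}$ are open sets and $T_i\subset\R^{n_i}$ are star-shaped domains with $K_i\times_LT_i\cong X_i$, then
\[(K_1\times\dots\times K_m)\times_L\Big(\bigcup_{t\in A}t_1T_1\times\dots\times t_mT_m\Big)\cong X_A.\]
\item If $Y_i\subset\R^{2n_i}$ are star-shaped domains with $Y_i\cong X_i$, then $Y_A\cong X_A$.
\end{enumerate}
\end{theorem}

If the $X_i$ are toric, so is $X_A$. When all $K_i$ and $T_i$ are intervals, (a) is the description of lagrangian products with a cube due to Ramos and Sepe \cite{RS}. One can now also use as factors the lagrangian bidisk \cite{Ram}, or the products of a simplex and a Voronoi cell from \cite{ORS}. For $A=\{t_1^{p/2}+t_2^{p/2}=1\}$, the set $X_A$ is the open $p$-product studied in \cite{HKO}, and (b) says that this operation is well defined on symplectomorphism classes.

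\begin{proof}[Proof of Theorem \ref{thm:hanner}]
Let $L$ be a linear isomorphism of $\R^n$. The symplectic maps $(q,p)\mapsto(Lq,L^{-T}p)$ and $(q,p)\mapsto(p,-q)$ show that
\begin{equation}\label{eq:linear}
W(LK)\cong W(K)\cong W(K^\circ)
\end{equation}
for every symmetric convex body $K$.

Suppose that $W(K_i)\cong X_i$ for $i=1,2$, where $X_i$ is a star-shaped domain. The support function of $K_1\times K_2$ is the sum of those of $K_1$ and $K_2$, so
\[\Int(K_1\times K_2)^\circ=\bigcup_{0<t<1}t\Int K_1^\circ\times(1-t)\Int K_2^\circ.\]
Theorem \ref{thm:products}(a) with $A=\{t_1+t_2=1\}$ then gives $W(K_1\times K_2)\cong X_1\times_2X_2$. By \eqref{eq:linear} the same argument applies to $K_1^\circ$ and $K_2^\circ$. Since $K_1\oplus K_2=(K_1^\circ\times K_2^\circ)^\circ$, we conclude that
\begin{equation}\label{eq:step}
W(K_1\times K_2)\cong X_1\times_2X_2\cong W(K_1\oplus K_2).
\end{equation}
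The choice $X_i=W(K_i)$ proves (i) and (ii).

Finally, $W([-1,1])$ is an open square of area $4$, so it is symplectomorphic to $B^2(4)$, see \cite{GS}. We also have $B^{2n_1}(4)\times_2B^{2n_2}(4)=B^{2n_1+2n_2}(4)$. The first assertion now follows from \eqref{eq:linear} and \eqref{eq:step} by induction on $n$.
\end{proof}

Wherever \eqref{eq:mahler} is available, Theorem \ref{thm:hanner} completes the classification of the symmetric lagrangian products that are balls.

\begin{cor}\label{cor:class}
Let $K,T\subset\R^n$ be symmetric convex bodies and suppose that \eqref{eq:mahler} holds for $K$. Then $\Int K\times_L\Int T$ is symplectomorphic to a ball if, and only if, $K$ is a Hanner polytope and $T=cK^\circ$ for some $c>0$.
\end{cor}

The hypothesis holds, for example, if $K$ is invariant under the coordinate reflections \cite{Mey,Rei87}, if $K$ is a zonoid \cite{Rei86}, or if $n=3$ \cite{IS}.

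Our last application is to disk cotangent bundles. For $0<\alpha\le2\pi$, let $\Sigma^n_\alpha$ be the set of points $(x_0,\dots,x_n)$ of the round unit sphere $S^n$ such that $x_0+ix_1=re^{i\phi}$ with $r>0$ and $0<\phi<\alpha$. In particular, $\Sigma^n_\pi$ is an open hemisphere. We denote by $D^*\Sigma^n_\alpha$ the set of covectors of norm less than $1$.

\begin{theorem}\label{thm:lunes}
For all $n\ge1$ and $0<\alpha\le2\pi$,
\[(D^*\Sigma^n_\alpha,\omega_{can})\cong(E(2\alpha,2\pi,\dots,2\pi),\omega_0).\]
In particular, the open disk cotangent bundle of an open hemisphere of $S^n$ is symplectomorphic to $B^{2n}(2\pi)$.
\end{theorem}

The case $n=2$, $\alpha=\pi$ is the theorem of \cite{FR} mentioned above.

\begin{rmk}
The approximation step in the proof of Theorem \ref{thm:fibered} parallels that of \cite{FR}, which builds on \cite{Ram,RS}. Two other ingredients have precedents. Correcting a family of symplectic maps by a shift in the variable conjugate to the parameter is the lifting step of symplectic folding \cite{LM,Sch}. Buse and Hind \cite{BH} used a construction of this kind, applied to rescalings of one embedding, to suspend ellipsoid embeddings to higher dimensions. Also, Proposition \ref{prop:limit} is a version of a standard exhaustion argument, compare \cite{LMS,PV,RS}. What we add is that the lifting can be done bijectively, along the flow of any compactly supported function, and that it depends on this function in a Hamiltonian way. This allows us to take limits without knowing that spaces of symplectic embeddings are connected.
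\end{rmk}

\noindent{\bf Structure of the paper:} Section 2 contains two basic facts about filtrations. Theorem \ref{thm:fibered} is proved in Section 3. In Section 4, we deduce Theorem \ref{thm:products} and Corollary \ref{cor:class}. Section 5 is devoted to Theorem \ref{thm:lunes}.

\section{Foundations of filtrations}

All manifolds are second countable and without boundary. The Hamiltonian vector field of a function $F$ is defined by $\iota_{X_F}\omega=dF$. Functions and forms on a factor of a product are identified with their pullbacks to the product.

Let $(\varphi,G)$ be an equivalence from $U$ to $V$. Restricting \eqref{eq:equiv} to $\{t\}\times U_t$ shows that $\varphi_t$ is symplectic. The map $(t,x)\mapsto(t,\varphi_t(x))$ is a bijective local diffeomorphism from $\widehat U$ to $\widehat V$, so $F_t=G(t,\cdot)\circ\varphi_t^{-1}$ defines a smooth function $F$ on $\widehat V$. Evaluating \eqref{eq:equiv} on $\partial_t$ and a vector $v$ tangent to $U_t$ gives $\omega'(\partial_t\varphi_t,d\varphi_t(v))=dG(v)$, that is,
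\begin{equation}\label{eq:ham}
\partial_t\varphi_t=X_{F_t}\circ\varphi_t.
\end{equation}

\subsection{Passing to the limit}

\begin{prop}\label{prop:limit}
If $U$ and $V$ are equivalent filtrations, then $U_\infty\cong V_\infty$.
\end{prop}

\begin{proof}
Let $k\ge1$ be an integer and let $C\subset U_k$ be compact. We claim that there is a symplectomorphism $\theta$ of $M'$, with compact support in $V_{k+1}$, such that
\begin{equation}\label{eq:theta}
\theta\circ\varphi_k=\varphi_{k+1}\quad\text{on }C.
\end{equation}
Indeed, the set $\{(t,\varphi_t(x))\mid k\le t\le k+1,\ x\in C\}$ is compact in $\widehat V$. Choose a smooth function $\chi$ with compact support in $\widehat V$ which equals $1$ near this set, and extend $\chi F$ by zero. For $k\le t\le k+1$ we have $V_t\subset V_{k+1}$, so during this time the Hamiltonian $\chi F$ is supported in a fixed compact subset of $V_{k+1}$. By \eqref{eq:ham}, the curves $t\mapsto\varphi_t(x)$ with $x\in C$ are among its trajectories. Its flow from time $k$ to time $k+1$ is the required map $\theta$.

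Every compact subset of $U_\infty$ lies in some $U_k$, and similarly for $V$. So we can choose increasing sequences of compact sets $P_k\subset U_k$ and $Q_k\subset V_k$, possibly empty for small $k$, whose interiors cover $U_\infty$ and $V_\infty$, respectively.

We define inductively symplectomorphisms $\eta_k$ of $M'$ with compact support in $V_k$. For such a map, $f_k=\eta_k\circ\varphi_k$ is a symplectomorphism from $U_k$ onto $V_k$. Start with $\eta_1=\mathrm{id}$ and $C_0=\emptyset$. Given $\eta_k$, consider the compact set
\[C_k=C_{k-1}\cup P_k\cup f_k^{-1}(Q_k)\subset U_k.\]
Let $\theta_k$ be given by the claim for $C=C_k$, and set $\eta_{k+1}=\eta_k\circ\theta_k^{-1}$. By \eqref{eq:theta}, on $C_k$ we have
\[f_{k+1}=\eta_k\circ\theta_k^{-1}\circ\varphi_{k+1}=\eta_k\circ\varphi_k=f_k.\]
Hence there is a map $f:U_\infty\to V_\infty$ which agrees with $f_k$ on $C_k$ for every $k$. It is smooth and symplectic because the interiors of the $C_k$ cover $U_\infty$. It is injective because any two points lie in a common $C_k$. It is onto because $f(C_k)\supset Q_k$.
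\end{proof}

\subsection{Example: dilations}

For $a\in[0,1]$ and $t>0$, define $\delta^a_t:\R^{2n}\to\R^{2n}$ by
\[\delta^a_t(q,p)=(t^aq,t^{1-a}p).\]
We will use $\delta^0_t$, which rescales the momenta by $t$, and $\delta^{1/2}_t$, which is multiplication by $\sqrt t$.

\begin{lemma}\label{lem:dilation}
Let $Y\subset\R^{2n}$ be an open set such that $\delta^a_t(Y)\subset Y$ for $0<t\le1$, and let $X\subset\R^{2n}$ be a star-shaped domain. If $Y\cong X$, then
\[U_t=\delta^a_t(Y)\qquad\text{and}\qquad V_t=\sqrt t\,X\]
are equivalent filtrations.
\end{lemma}

\begin{proof}
The sets $U_t$ increase with $t$. If $z\in U_t$, then $\delta^a_{1/t}(z)\in Y$. As $Y$ is open, $z\in U_s$ for all $s$ close to $t$. So $U$ is a filtration, and the same argument applies to $V$.

The form $\lambda_a=\sum_i\big(a\,q_i\,dp_i-(1-a)\,p_i\,dq_i\big)$ is a primitive of $\omega_0$. Regard $\delta^a$ as a map $(0,\infty)\times\R^{2n}\to\R^{2n}$. The terms of $(\delta^a)^*\lambda_a$ which contain $dt$ are $a(1-a)\langle q,p\rangle\,dt$ and its negative. Therefore
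\begin{equation}\label{eq:scale}
(\delta^a)^*\lambda_a=t\lambda_a\quad\text{on }(0,\infty)\times\R^{2n}.
\end{equation}

Let $f:Y\to X$ be a symplectomorphism. Since $X$ is contractible, so is $Y$, and hence $f^*\lambda_{1/2}=\lambda_a+dS$ for some smooth function $S$ on $Y$. On $\widehat U$, define
\[\varphi(t,z)=\sqrt t\,f\big(\delta^a_{1/t}(z)\big),\qquad G(t,z)=S\big(\delta^a_{1/t}(z)\big).\]
Each $\varphi_t$ is a diffeomorphism from $U_t$ onto $V_t$. Using \eqref{eq:scale} for the exponents $1/2$ and $a$, we obtain
\[\varphi^*\lambda_{1/2}=t\,(t^{-1}\lambda_a+dG)=\lambda_a+t\,dG.\]
The exterior derivative of this identity is \eqref{eq:equiv}.
\end{proof}

\section{First integrals and symplectomorphisms}

Throughout this section, $U$, $V$, $(N,\sigma)$ and $h$ are as in Theorem \ref{thm:fibered}, and $(\varphi,G)$ is an equivalence from $U$ to $V$. We would like to treat $h$ as a first integral and the time along its flow as the conjugate variable. In the case of Hanner polytopes, $h$ is only piecewise linear and its flow runs into the boundary. So we begin with an approximation, which plays the role of the barrier potential in \cite{FR}.

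\subsection{Approximation}

\begin{lemma}\label{lem:approx}
There is a smooth function $H:(0,\infty)\times N\to[0,\infty)$ such that the functions $h_s=H(s,\cdot)$ have compact support, are nondecreasing in $s$, and converge pointwise to $h$ as $s\to\infty$.
\end{lemma}

\begin{proof}
By lower semicontinuity, $O=\{(y,t)\in N\times\R\mid0<t<h(y)\}$ is open. Choose a smooth proper function $\rho:O\to[0,\infty)$. Choose also a smooth nondecreasing function $\kappa:\R\to[0,1]$ which vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Let
\[H(s,y)=\int_0^{h(y)}\kappa\big(s-\rho(y,t)\big)\,dt.\]
For $s\le s_0$, the integrand vanishes outside the compact subset $\{\rho\le s_0\}$ of $O$. Its extension by zero to $(0,\infty)\times N\times\R$ is therefore smooth, and $H$ is the integral of this extension over $t\in\R$. So $H$ is smooth and each $h_s$ has compact support. On $O$ the integrand is nondecreasing in $s$ and tends to $1$. The remaining statements follow by monotone convergence.
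\end{proof}

\subsection{The conjugate variable}

Let $\psi_s^\tau$ be the time-$\tau$ flow of $X_{h_s}$ on $N$. It exists for all $\tau$, since $h_s$ has compact support, and it preserves $h_s$. On $\R\times(0,\infty)\times N$ we define the smooth maps
\[\Psi(\tau,s,y)=\psi^\tau_s(y),\qquad R(\tau,s,y)=\int_0^\tau(\partial_sH)\big(s,\psi^u_s(y)\big)\,du.\]

\begin{lemma}\label{lem:flow}
On $\R\times(0,\infty)\times N$ we have
\begin{equation}\label{eq:flow}
\Psi^*\sigma=\sigma+d\tau\wedge dH+ds\wedge dR,
\end{equation}
where $dH$ is the differential of $H(s,y)$ in both variables.
\end{lemma}

\begin{proof}
Differentiating the conservation law $H(s,\Psi(\tau,s,y))=H(s,y)$ gives
\[dh_s\circ d\Psi+(\partial_sH)(s,\Psi)\,ds=dH.\]
Since $\partial_\tau\Psi=X_{h_s}\circ\Psi$, it follows that
\[\iota_{\partial_\tau}\Psi^*\sigma=dh_s\circ d\Psi=dH-(\partial_\tau R)\,ds.\]
This is also the contraction of the right side of \eqref{eq:flow} with $\partial_\tau$. So the difference $\beta$ of the two sides is a closed form with $\iota_{\partial_\tau}\beta=0$. By Cartan's formula, $\beta$ is invariant under translations in $\tau$, and hence it is the pullback of its restriction to $\{\tau=0\}$. There $\Psi(0,s,y)=y$ and $R=0$, so this restriction vanishes.
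\end{proof}

\subsection{The symplectomorphism}

\begin{proof}[Proof of Theorem \ref{thm:fibered}]
Put $U'_s=U[h_s]$ and $V'_s=V[h_s]$. The sets $U'_s$ increase with $s$, and
\[\widehat{U'}=\{(s,x,y)\mid(H(s,y),x)\in\widehat U\}\]
is open. So $U'$ is a filtration in $M\times N$. We have $U'_s\subset U[h]$ because $h_s\le h$. Conversely, if $(x,y)\in U[h]$, then $x\in U_t$ for some $t<h(y)$, and $h_s(y)>t$ for large $s$. The same holds for $V$, so
\begin{equation}\label{eq:union}
U'_\infty=U[h],\qquad V'_\infty=V[h].
\end{equation}
In particular, these sets are open.

We now show that $U'$ and $V'$ are equivalent. On $\widehat{U'}$, let $g(s,x,y)=G(h_s(y),x)$ and define
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi(s,x,y)&=\Big(\varphi_{h_s(y)}(x),\ \psi_s^{\,g(s,x,y)}(y)\Big),\\
G'(s,x,y)&=R\big(g(s,x,y),s,y\big).
\end{aligned}
\end{equation}
Both maps are smooth. Since $\psi_s^\tau$ preserves $h_s$, the map $\Phi_s=\Phi(s,\cdot,\cdot)$ sends $U'_s$ to $V'_s$. For the same reason, a point $(x',y')\in V'_s$ has exactly one preimage $(x,y)$, which is found by setting successively
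\[t=h_s(y'),\qquad x=\varphi_t^{-1}(x'),\qquad y=\psi_s^{-G(t,x)}(y').\]
This preimage depends smoothly on $(x',y')$. Thus $\Phi_s:U'_s\to V'_s$ is a diffeomorphism.

To compute the pullback of the symplectic form, we substitute $t=H$ in \eqref{eq:equiv} and $\tau=g$ in \eqref{eq:flow}. This gives
\[
\begin{aligned}
\Phi^*(\omega'\oplus\sigma)&=(\omega+dH\wedge dg)+(\sigma+dg\wedge dH+ds\wedge dG')\\
&=\omega\oplus\sigma+ds\wedge dG'.
\end{aligned}
\]
So $(\Phi,G')$ is an equivalence from $U'$ to $V'$. Proposition \ref{prop:limit} and \eqref{eq:union} now yield $U[h]\cong V[h]$.
\end{proof}

\section{Lagrangian products}

\subsection{Replacing the factors}

\begin{prop}\label{prop:factors}
For $i=1,\dots,m$, let $U^i$ and $V^i$ be equivalent filtrations in $M_i$ and $M_i'$. Then, for every $A\subset(0,\infty)^m$,
\[\bigcup_{t\in A}U^1_{t_1}\times\dots\times U^m_{t_m}\ \cong\ \bigcup_{t\in A}V^1_{t_1}\times\dots\times V^m_{t_m}.\]
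\end{prop}

\begin{proof}
It suffices to replace one filtration while keeping the others fixed, and by symmetry we may take it to be the first. Let $N=M_2\times\dots\times M_m$ and define
\[h(y)=\sup\{t_1\mid t\in A,\ y\in U^2_{t_2}\times\dots\times U^m_{t_m}\},\]
with $\sup\emptyset=0$. This is a supremum of positive multiples of characteristic functions of open sets, so it is lower semicontinuous. For any filtration $U$ and any set $I\subset(0,\infty)$, we have $\bigcup_{t\in I}U_t=U_{\sup I}$. Consequently,
\[
\begin{aligned}
U^1[h]&=\bigcup_{t\in A}U^1_{t_1}\times U^2_{t_2}\times\dots\times U^m_{t_m},\\
V^1[h]&=\bigcup_{t\in A}V^1_{t_1}\times U^2_{t_2}\times\dots\times U^m_{t_m}.
\end{aligned}
\]
These sets are symplectomorphic by Theorem \ref{thm:fibered}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}]
Let $V^i_t=\sqrt t\,X_i$. For (a), Lemma \ref{lem:dilation} with $a=0$ shows that $U^i_t=K_i\times_LtT_i$ is a filtration equivalent to $V^i$. After grouping the position coordinates and the momentum coordinates, the left side in Proposition \ref{prop:factors} becomes the lagrangian product in the statement, and the right side is $X_A$. For (b), we argue in the same way with $a=1/2$ and $U^i_t=\sqrt t\,Y_i$.
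\end{proof}

\subsection{Symmetric products that are balls}

We use the main computation of \cite{AKO}: for symmetric convex bodies $K,T\subset\R^n$, the Hofer--Zehnder capacity of their product is
\begin{equation}\label{eq:ako}
c_{HZ}(K\times_LT)=4\max\{r>0\mid rT^\circ\subset K\}.
\end{equation}
By monotonicity and conformality, the interior of $K\times_LT$ has the same capacity.

\begin{proof}[Proof of Corollary \ref{cor:class}]
Rescaling $T$ multiplies the symplectic form by a positive constant, so it does not affect whether the product is a ball. Hence the condition is sufficient by Theorem \ref{thm:hanner}.

Conversely, suppose that $\Int K\times_L\Int T$ is symplectomorphic to a ball. Rescale $T$ so that the maximum in \eqref{eq:ako} is $1$. Then $K^\circ\subset T$, and the ball must be $B^{2n}(4)$. Comparing volumes and using \eqref{eq:mahler}, we get
\[\frac{4^n}{n!}=\vol(K)\vol(T)\ge\vol(K)\vol(K^\circ)\ge\frac{4^n}{n!}.\]
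Equality in the first inequality forces $T=K^\circ$, and equality in the second forces $K$ to be a Hanner polytope.
\end{proof}

\section{Disk cotangent bundles of hemispheres}

We end with the proof of Theorem \ref{thm:lunes}. The sign convention for $\omega_{can}$ is immaterial, since $p\mapsto-p$ preserves a disk cotangent bundle. We take $\omega_{can}=\omega_0$ in cotangent coordinates. The following lemma gives explicit action-angle coordinates for the reduced geodesic flow of the sphere.

\begin{lemma}\label{lem:archimedes}
Let $N=(0,\pi)\times(-1,1)$ with the form $d\theta\wedge dp_\theta$, and let $h=\sin\theta\,\sqrt{1-p_\theta^2}$. There is a symplectomorphism $w:N\to B^2(2\pi)$ such that $\pi|w|^2=2\pi(1-h)$.
\end{lemma}

\begin{proof}
By Archimedes' theorem,
\[(u_1,u_2,u_3)=\Big(\sqrt{1-p_\theta^2}\,\cos\theta,\ \sqrt{1-p_\theta^2}\,\sin\theta,\ p_\theta\Big)\]
is an area-preserving diffeomorphism from $N$ onto $\{u\in S^2\mid u_2>0\}$, and $u_2=h$. Lambert's azimuthal projection
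\[w=\sqrt{\frac{2}{1+u_2}}\,(u_1,\pm u_3)\]
is an area-preserving diffeomorphism from this hemisphere onto $B^2(2\pi)$, and $|w|^2=2(1-u_2)$. For one choice of the sign, the composition preserves the orientation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lunes}]
We use induction on $n$. For $n=1$, the bundle is the rectangle $(0,\alpha)\times(-1,1)$, which is symplectomorphic to the disk of area $2\alpha$.

For $n\ge2$, the map $(x,\theta)\mapsto(x\sin\theta,\cos\theta)$ identifies $\Sigma^n_\alpha$ with $\Sigma^{n-1}_\alpha\times(0,\pi)$, endowed with the metric $\sin^2\theta\,g_{n-1}+d\theta^2$. Here $g_{n-1}$ is the round metric of $S^{n-1}$. In particular, each $\Sigma^n_\alpha$ has global coordinates, and we regard its cotangent bundle as an open subset of $\R^{2n}$. Let
\[U_t=\{(q,p)\in T^*\Sigma^{n-1}_\alpha\mid\Vert p\Vert<t\}=\delta^0_t(D^*\Sigma^{n-1}_\alpha).\]
With $N$ and $h$ as in Lemma \ref{lem:archimedes}, we have
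\[D^*\Sigma^n_\alpha=\Big\{\frac{\Vert p\Vert^2}{\sin^2\theta}+p_\theta^2<1\Big\}=U[h].\]
For $z\in\C^{n-1}$, let
\[Q(z)=\frac{\pi|z_1|^2}{2\alpha}+\sum_{i=2}^{n-1}\frac{\pi|z_i|^2}{2\pi}.\]
By the induction hypothesis and Lemma \ref{lem:dilation}, $U$ is equivalent to the filtration $V_t=\{Q<t\}$. Theorem \ref{thm:fibered} and Lemma \ref{lem:archimedes} then give
\[D^*\Sigma^n_\alpha\cong\{(z,y)\in\C^{n-1}\times N\mid Q(z)<h(y)\}\cong\Big\{(z,w)\in\C^n\ \Big|\ Q(z)+\frac{\pi|w|^2}{2\pi}<1\Big\}.\]
The last set is $E(2\alpha,2\pi,\dots,2\pi)$.
\end{proof}

\end{document}
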